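\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb}
\newcommand{\Proof}{\noindent{\bf Proof: }}
\newcommand{\qed}{\hfill$\blacksquare$\medskip}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{definition}[prop]{Definition}
\newtheorem{corollary}[prop]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\K}{\mathcal K}
\newcommand{\mm}{\mathfrak m}
\newcommand{\hh}{\mathfrak h}
\newcommand{\sll}{\mathfrak{sl}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\td}{\operatorname{trdeg}}
\title{Explicit Families of Generic Oval Billiards}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give one explicit entire function $E$, depending on three parameters, which makes the periodic orbits of oval billiards generic for all periods at once. When $E$ is added to the support function of any smooth oval, all periodic orbits are nondegenerate for almost every value of the parameters. When the oval is algebraic, one parameter suffices and only countably many of its values are exceptional. In that case every perturbed table, without exception, has finitely many orbits of each period. The proofs rest on an inequality of Ax--Schanuel type.
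\end{abstract}

\section{Introduction}

An oval is a closed convex plane curve with positive curvature. We describe it by its support function $h(\varphi)$, where $\varphi\in S^1=\R/2\pi\Z$ is the direction of the outward normal. The curve is then $\alpha(\varphi)=(h+ih')e^{i\varphi}$, and a periodic function $h$ defines an oval exactly when the radius of curvature $R=h+h''$ is positive.

A billiard trajectory leaving $\alpha(\varphi)$ at an angle $\theta$ with the tangent is recorded by the point $(\varphi,\theta)\in S^1\times(0,\pi)$. Passing to the next impact defines the billiard map $T_h$. It preserves $R\sin\theta\,d\varphi\,d\theta$, and it is smooth or analytic when $h$ is. An $n$-periodic orbit is \emph{nondegenerate} if $\tr DT_h^n\neq\pm2$ at its points. We call it \emph{nonresonant} if no eigenvalue of $DT_h^n$ is a root of unity.

Dias Carneiro, Oliffson Kamphorst and Pinto-de-Carvalho \cite{dop} proved that a generic $C^2$ oval has finitely many orbits of each period, all nondegenerate and at least one hyperbolic. Related generic results are due to Petkov and Stojanov \cite{ps}, Kozlov and Treshchev \cite{kt}, and Xia and Zhang \cite{xz}. Recently Baldom\'a, Florio, Leguil and Seara \cite{bfls} showed that, for generic analytic ovals, the maximizing orbits are hyperbolic and have only transversal homoclinic points. These arguments choose a new perturbation for each orbit, so they need an infinite dimensional space of tables and exhibit no particular one. Within a finite dimensional family much less is known. Fierobe and Sorrentino \cite{fs} proved that, in an analytic one-parameter family, an invariant graph of periodic points with a given rotation number exists either for all parameters or for a discrete set of them. Weinreich \cite{wei} proved that the periodic points of a generic algebraic curve of given degree have measure zero.

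Here we replace Baire genericity by an explicit family. For $s=(t,a,b)\in\R\times\R\times(0,\infty)$ let
\begin{equation}\label{eq:family}
h_s=h_0+E_s,\qquad
E_s(\varphi)=\operatorname{Re}\sum_{k\geq1}\frac{t^k\,e^{ik\varphi}}{k!\,(a+i)_k\,(b)_k},
\end{equation}
where $(x)_k=x(x+1)\cdots(x+k-1)$. Note that $h_s=h_0$ when $t=0$. Suppose first that $h_0$ is algebraic, for instance an ellipse or a trigonometric polynomial, and that $b\notin\Z$ and $b-2a\notin\Q$. We show that \emph{every} oval $h_s$ with $t\neq0$ has finitely many orbits of each period (Theorem~\ref{teo:finite}). For all but countably many $t$ these orbits are all nonresonant (Theorem~\ref{teo:count}). We then remove the hypothesis on $h_0$: for \emph{every} $C^\infty$ function $h_0$ and almost every $s$, all periodic orbits are nonresonant (Theorem~\ref{teo:smooth}). So the property is prevalent in the sense of \cite{hsy}, and a single three-parameter family detects it for all ovals and all periods.

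The idea is a count. The vertices of a periodic trajectory determine the normals at those vertices, so a trajectory with $k$ vertices carries only $2k$ independent quantities. If the vertices could move, a transcendence inequality would force $2k+1$. The inequality is proved with the invariant differential forms of Ax \cite{ax}, as they were adapted to connections by Bl\'azquez-Sanz, Casale, Freitag and Nagloo \cite{bcfn}. To eliminate an arbitrary $h_0$ we differentiate in two parameters, in the spirit of Ostrowski's comparison between functions of one and of two variables \cite{ost}.

\section{Hypergeometric Perturbations}

\subsection{The differential equation}

For a sign $\sigma=\pm$, consider the entire function
$$F^\sigma(z)=\sum_{k\geq0}\frac{z^k}{k!\,(a+\sigma i)_k\,(b)_k}.$$
With $D=z\,d/dz$, it satisfies $D(D+a+\sigma i-1)(D+b-1)F^\sigma=zF^\sigma$. So the vector $y^\sigma=(F^\sigma,DF^\sigma,D^2F^\sigma)^T$ solves a system $Dy=A^\sigma(z)y$. The companion matrix $A^\sigma$ is polynomial in $z,a,b$, and its trace does not depend on $z$. Differentiating (\ref{eq:family}) in $\varphi$ gives
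\begin{equation}\label{eq:jet}
2\,(E_s+1,\,-iE_s',\,-E_s'')^T=y^+(te^{i\varphi})+J\,y^-(te^{-i\varphi}),\qquad J=\operatorname{diag}(1,-1,1).
\end{equation}

\begin{definition}
The pair $(a,b)$ is admissible if $b\notin\Z$ and $b-2a\notin\Q$.
\end{definition}

In this section $(a,b)$ is a fixed admissible pair. Let $\hat A^\sigma=A^\sigma-\frac13(\tr A^\sigma)I$. The system $Dy=\hat A^\sigma y$ is singular only at $0$ and $\infty$. At $\infty$ its formal solutions have as exponential parts the three determinations of $3z^{1/3}$. At $0$ it is regular singular, with exponents
\begin{equation}\label{eq:exp}
\lambda_0=\tfrac{a+b-2+\sigma i}{3},\qquad
\lambda_1=\tfrac{b-2a+1-2\sigma i}{3},\qquad
\lambda_2=\tfrac{a-2b+1+\sigma i}{3}.
\end{equation}
No two of them differ by an integer. Of the three eigenvalues $e^{2\pi i\lambda_k}$ of the monodromy, two have the same modulus and $e^{2\pi i\lambda_1}$ has a different one.

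We will also need derivatives with respect to $(a,b)$. Let $\mm=(\epsilon_1,\epsilon_2)$ and
$$\Lambda_m=\C[\epsilon_1,\epsilon_2]/\mm^{m+1},\qquad d_m=\dim\Lambda_m=\tfrac12(m+1)(m+2).$$
Replacing $(a,b)$ by $(a+\epsilon_1,b+\epsilon_2)$ turns $y^\sigma$, $A^\sigma$ and $\hat A^\sigma$ into functions with entries in $\Lambda_m$. The \emph{coefficients} of such an object are the coordinates of its entries in the monomial basis of $\Lambda_m$. For $m=0$ nothing has changed.

We use the following facts of differential Galois theory \cite{vdps}. The dimension of the Galois group is the transcendence degree, over $\C(z)$, of the entries of a fundamental matrix. The group contains the monodromy, and also the exponential torus and the formal monodromy of each singular point. The case $m=0$ of the next lemma is classical \cite{bbh,katz}, and the case $m=1$ is a standard argument of parametrized Galois theory \cite{cs}.

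\begin{lemma}\label{lem:galois}
For $m=0$ and $m=1$, the Galois group $G$ of $Dy=\hat A^\sigma y$ over $\C(z)$ is $SL_3(\Lambda_m)$.
\end{lemma}

\Proof
Since $\tr\hat A^\sigma=0$, we have $G\subset SL_3(\Lambda_m)$.

Let $m=0$. The three exponential parts at $\infty$ span a $\Z$-module of rank two, so the exponential torus is a maximal torus $H$ of $SL_3$. The formal monodromy permutes its three eigenlines cyclically. This permutation has two orbits on the six roots, and the root spaces of either orbit generate $\sll_3$. Hence either $G=SL_3$ or the identity component of $G$ is $H$.

In the second case $G/H$ is a group of permutations of the eigenlines containing a $3$-cycle. It is the Galois group of a finite extension of $\C(z)$ unramified over $\C^*$, so it is generated by the monodromy $M$ around $0$. Then $M$ acts as a $3$-cycle and $M^3$ is scalar. This is impossible, because the eigenvalues of $M$ do not all have the same modulus.

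Let $m=1$. The group $G$ maps onto $SL_3(\C)$, and the kernel is an invariant subspace $\sll_3\otimes V$ of $\sll_3\otimes\mm$. Suppose that $V\neq\mm$. Choose a quotient $\Lambda_1\to\C[\epsilon]/(\epsilon^2)$, $\epsilon_k\mapsto c_k\epsilon$, which kills $V$ and has $(c_1,c_2)\neq0$. The image of $G$ maps isomorphically onto $SL_3(\C)$, so it is conjugate to $SL_3(\C)$ by the Levi--Malcev theorem. The characteristic polynomial of $M$ is therefore independent of $\epsilon$. Its roots are simple, so each $\lambda_k(a+c_1\epsilon,b+c_2\epsilon)$ is independent of $\epsilon$. By (\ref{eq:exp}) this forces $c_1=c_2=0$, a contradiction.
\qed

The next lemma says that our two systems have no algebraic symmetries. It is the reason for the $i$ in (\ref{eq:family}).

\begin{lemma}\label{lem:sym}
Let $m=0$. Let $z_1,z_2$ be nonconstant meromorphic functions on a compact connected Riemann surface $X$, and let $B$ be either $\hat A^{\sigma_1}$ or $-(\hat A^{\sigma_1})^T$. Suppose that an invertible matrix $g$ of meromorphic functions on $X$ satisfies
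\begin{equation}\label{eq:gauge}
dg=\hat A^{\sigma_2}(z_2)\,g\,\frac{dz_2}{z_2}-g\,B(z_1)\,\frac{dz_1}{z_1}.
\end{equation}
Then $z_1=z_2$ and $\sigma_1=\sigma_2$.
\end{lemma}

\Proof
Multiplication by $g$ takes the solutions of the system $B$, pulled back by $z_1$, to those of the system $\hat A^{\sigma_2}$, pulled back by $z_2$. So at each point of $X$ the two pulled back systems have conjugate monodromies and the same exponential parts, up to bounded terms.

Nontrivial exponential parts occur exactly at the poles of $z_k$. Among the other points, nontrivial monodromy occurs exactly at the zeros of $z_k$. Hence $z_1$ and $z_2$ have the same poles and the same zeros.

Put $\nu=1$ if $B=\hat A^{\sigma_1}$, and $\nu=-1$ otherwise. At a common zero, of orders $p_1$ and $p_2$, compare the eigenvalues of the monodromy whose modulus differs from the other two. We get
$$p_2\,\frac{b-2a+1-2\sigma_2i}{3}\equiv\nu p_1\,\frac{b-2a+1-2\sigma_1i}{3}\pmod\Z.$$
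The imaginary parts give $p_1=p_2$ and $\sigma_2=\nu\sigma_1$. Since $b-2a$ is irrational, the real parts give $\nu=1$. So $\sigma_1=\sigma_2$.

At a common pole we now have $z_2^{1/3}=z_1^{1/3}+O(1)$ for suitable determinations, and so $z_2/z_1\to1$. Thus $z_2/z_1$ is holomorphic on $X$ and equals $1$ at the poles of $z_1$. It is identically $1$.
\qed

\subsection{Algebraic independence}

Let $\K=\C((\tau))$ and $\partial=d/d\tau$. Transcendence degrees are taken over $\C$ unless otherwise stated. If $z\in\C[[\tau]]$ and $z(0)\neq0$, formal substitution defines $y^\sigma(z)\in(\Lambda_m\otimes\K)^3$.

\begin{prop}\label{prop:as}
Let $m\geq0$ and $N\geq1$. Let $z_1,\dots,z_N\in\C[[\tau]]$ be nonconstant, with $z_j(0)\neq0$, and let $\sigma_1,\dots,\sigma_N$ be signs such that the pairs $(z_j,\sigma_j)$ are distinct. Let $K_1$ be the field generated over $\C$ by the $z_j$ and the coefficients of the $y^{\sigma_j}(z_j)$. Then
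$$\td K_1\geq3Nd_m+1.$$
\end{prop}

\Proof
Near $z_j(0)$ choose a fundamental matrix of $Dy=A^{\sigma_j}y$, with entries in $\Lambda_m$, whose first column is $y^{\sigma_j}$. Substituting $z_j$ gives a matrix $Y_j\in GL_3(\Lambda_m\otimes\K)$. Let $K$ be generated by the $z_j$ and the coefficients of the $Y_j$.

We work with the K\"ahler differentials of $\K$ over $\C$. The differentials of the elements of a subfield span, over $\K$, a space whose dimension is the transcendence degree of that subfield. Define
$$\omega_j=Y_j^{-1}\Big(dY_j-A^{\sigma_j}(z_j)\,Y_j\,\frac{dz_j}{z_j}\Big),\qquad\omega=(\omega_1,\dots,\omega_N).$$
This is a form with values in the complex Lie algebra $\mathfrak g=\mathfrak{gl}_3(\Lambda_m)^N$. The differential equation gives $\omega(\partial)=0$, and a direct computation gives $d\omega=-\omega\wedge\omega$.

\medskip\noindent{\it Step 1: a Lie subalgebra.}
By Cartan's formula, the Lie derivative of $\omega$ along $\partial$ vanishes. It follows that scalar components of $\omega$ which are independent over $\C$ are independent over $\K$. Indeed, take a shortest relation over $\K$, with one coefficient equal to $1$. Its Lie derivative is a shorter relation, so all its coefficients are constant.

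Write $\omega=\sum_p\eta_p\otimes X_p$, where the $\eta_p$ are a basis of the span of the scalar components and $X_p\in\mathfrak g$. Let $\hh$ be the span of the $X_p$, which are independent. For any linear map $\pi$ on $\mathfrak g$, the dimension of $\pi(\hh)$ is that of the span of the components of $\pi(\omega)$. Reducing $d\omega=-\omega\wedge\omega$ modulo $\hh$, and using the independence of the $\eta_p\wedge\eta_q$ for $p<q$, we see that $\hh$ is a subalgebra. The $\eta_p$ lie in the span of $dK$ and vanish on $\partial$, while $dz_1(\partial)\neq0$. Hence
\begin{equation}\label{eq:lower}
\td K\geq\dim\hh+1.
\end{equation}

Let $\hat\hh$ be the projection of $\hh$ to $\mathfrak s=\sll_3(\Lambda_m)^N$ along the center of $\mathfrak g$. The traceless part of $\omega_j$ is
$$\hat\omega_j=\hat Y_j^{-1}\Big(d\hat Y_j-\hat A^{\sigma_j}(z_j)\,\hat Y_j\,\frac{dz_j}{z_j}\Big),\qquad
\hat Y_j=z_j^{-\tr A^{\sigma_j}/3}\,Y_j,$$
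because $\det\hat Y_j$ is constant. In the next three steps we prove that $\hat\hh=\mathfrak s$.

\medskip\noindent{\it Step 2: one factor.}
Let $m'=\min(m,1)$. Since $z_j$ is nonconstant, Lemma~\ref{lem:galois} shows that the coefficients of $\hat Y_j$ modulo $\mm^{m'+1}$ have transcendence degree $8d_{m'}$ over $\C(z_j)$. So the corresponding components of $\hat\omega_j$ span a space of dimension $8d_{m'}$, even modulo $dz_j$. Therefore $\hat\hh$ maps onto the $j$-th factor $\sll_3(\Lambda_{m'})$.

\medskip\noindent{\it Step 3: two factors.}
In this step everything is reduced modulo $\mm$. Suppose that the image of $\hat\hh$ in two of the factors, say the first two, is a proper subalgebra of $\sll_3\times\sll_3$. By Goursat's lemma it is the graph of an automorphism of $\sll_3$. So there is a constant matrix $C$ such that
$$\hat\omega_2=C^{-1}\hat\omega_1C\qquad\text{or}\qquad\hat\omega_2=-C^{-1}\hat\omega_1^TC.$$
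In the first case put $Z=\hat Y_1C$ and $B=\hat A^{\sigma_1}$. In the second put $Z=(\hat Y_1^T)^{-1}C$ and $B=-(\hat A^{\sigma_1})^T$. In both cases $\hat\omega_2=Z^{-1}(dZ-B(z_1)Z\,dz_1/z_1)$, which says that $g=\hat Y_2Z^{-1}$ satisfies (\ref{eq:gauge}). In particular $dg$ is a combination of $dz_1$ and $dz_2$, and so the entries of $g$ are algebraic over $\C(z_1,z_2)$.

If $z_1$ and $z_2$ were algebraically independent, giving $z_1$ a generic constant value would produce an algebraic fundamental matrix of $Dy=\hat A^{\sigma_2}y$. This is impossible by Lemma~\ref{lem:galois}. So $\C(z_1,z_2,g)$ is the function field of a compact Riemann surface, and Lemma~\ref{lem:sym} gives $(z_1,\sigma_1)=(z_2,\sigma_2)$, contrary to the hypothesis.

Thus $\hat\hh$ maps onto every factor and onto every pair of factors. As $\sll_3$ is simple, the Goursat--Kolchin--Ribet lemma \cite{katz} shows that $\hat\hh$ maps onto $\sll_3^N$.

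\medskip\noindent{\it Step 4: higher orders.}
Let $m\geq1$. Filtering $\hat\hh$ by the powers of $\mm$ gives a graded subalgebra $\bigoplus_k\hh_k$ of $\bigoplus_k(\sll_3\otimes\mm^k/\mm^{k+1})^N$. By Step 3, $\hh_0=\sll_3^N$.

Fix $j$, and let $V\in\sll_3\otimes\mm/\mm^2$ and $W\in\sll_3$. By Step 2 there is $X\in\hat\hh$ whose $j$-th component is $V$ modulo $\mm^2$. By Step 3 there is $X'\in\hat\hh$ which, modulo $\mm$, equals $W$ in the $j$-th place and $0$ elsewhere. Then $[X,X']$ vanishes modulo $\mm$, and its class in $\hh_1$ has $j$-th component $[V,W]$. Bracketing once more with the $j$-th factor of $\hh_0$ kills the other components. Since $[\sll_3,\sll_3]=\sll_3$, it follows that $\hh_1$ is the whole of degree one. Degrees zero and one generate the graded algebra, and so $\hat\hh=\mathfrak s$.

\medskip\noindent{\it Step 5: the count.}
Now $\hh\supset[\hh,\hh]=[\mathfrak s,\mathfrak s]=\mathfrak s$. Let $r$ be the transcendence degree, over $\C(z_1,\dots,z_N)$, of the coefficients of the $\det Y_j$. Modulo the $dz_j$ we have $\tr\omega_j=d(\det Y_j)/\det Y_j$. So the projection of $\hh$ to the center has dimension at least $r$, and (\ref{eq:lower}) gives
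$$\td K\geq8Nd_m+r+1.$$
On the other hand, $Y_j$ is determined rationally by its first column, its determinant and five more entries, since some cofactor of its third column is invertible. Hence $\td K\leq\td K_1+r+5Nd_m$, and the proposition follows.
\qed

\section{Periodic Orbits}

\subsection{Inscribed polygons}

Consider a fixed point of $T_h^n$. Let $P_j=(\xi_j,\zeta_j)=\alpha(\varphi_j)$, $j\in\Z/n\Z$, be the vertices of its trajectory. A vertex may be visited more than once, but consecutive vertices are distinct. Let $\kappa_j=1/R(\varphi_j)$, $l_j=\|P_{j+1}-P_j\|$ and $v_j=(P_{j+1}-P_j)/l_j$. The law of reflection reads
\begin{equation}\label{eq:refl}
2\sin\theta_j=\|v_{j-1}-v_j\|,\qquad(\cos\varphi_j,\sin\varphi_j)=\frac{v_{j-1}-v_j}{\|v_{j-1}-v_j\|}.
\end{equation}
At $\varphi_j$ we also have
\begin{equation}\label{eq:h}
h=\xi_j\cos\varphi_j+\zeta_j\sin\varphi_j,\qquad
h'=-\xi_j\sin\varphi_j+\zeta_j\cos\varphi_j,\qquad
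h''=\kappa_j^{-1}-h.
\end{equation}
So $l_j$, $\sin\theta_j$, $e^{i\varphi_j}$, $h(\varphi_j)$ and $h'(\varphi_j)$ are obtained from the coordinates of the vertices by field operations and square roots of positive quantities. The table itself does not appear in these expressions.

The usual formula for the derivative of the billiard map \cite{kt} gives
$$\tr DT_h^n=\Theta(P,\kappa):=\tr\prod_{j=n}^{1}
\begin{pmatrix}1&l_j\\0&1\end{pmatrix}
\begin{pmatrix}-1&0\\2\kappa_j/\sin\theta_j&-1\end{pmatrix}.$$
We regard $\Theta$ as a polynomial in the curvatures at the \emph{distinct} vertices. Its part of degree $n$ is the single monomial $\prod_j(2l_j\kappa_j/\sin\theta_j)$, whose coefficient is positive. Hence, for every polygon and every $c\in\R$,
\begin{equation}\label{eq:nonconst}
\Theta(P,\cdot)-c\ \text{ is a nonconstant polynomial.}
\end{equation}
The dependence of the trace on the curvatures is also the starting point of \cite{dop}.

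Finally, the exterior angles of a closed polygon add up to at least $2\pi$. So, as observed in \cite{dop}, the orbit has a point in the compact cylinder $C_n=S^1\times[\pi/n,\pi-\pi/n]$. In particular, if all fixed points of $T_h^n$ are isolated, there are finitely many of them.

\subsection{Perturbations of algebraic ovals}

\begin{definition}
A real analytic function $h_0$ on $S^1$ is algebraic if $Q(e^{i\varphi},h_0(\varphi))\equiv0$ for some nonzero polynomial $Q$.
\end{definition}

The derivatives of such a function are also algebraic. Trigonometric polynomials are examples, and so is the support function of any analytic oval contained in an algebraic curve.

We will use the curve selection lemma \cite{loj}: a point in the closure of a semianalytic set is the endpoint of a real analytic arc which, apart from that endpoint, lies in the set.

\begin{theorem}\label{teo:finite}
Let $h_0$ be algebraic and $(a,b)$ admissible. For every $t\neq0$ such that $h_s$ is an oval, $T_{h_s}$ has finitely many orbits of each period.
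\end{theorem}

\Proof
Otherwise, for some $n$, the fixed points of $T_{h_s}^n$ accumulate in $C_n$. So there is a nonconstant analytic arc of fixed points, with parameter $\tau$. Along it the angles $\varphi_j$ are analytic germs, and they are not all constant because they determine the orbit. Let $\phi_1,\dots,\phi_k$ be the distinct nonconstant ones, as germs with values in $S^1$. The remaining vertices do not move.

Let $L$ be the algebraic closure in $\K$ of the field generated by the coordinates of the $k$ moving vertices. Then $\td L\leq2k$. By (\ref{eq:refl}) and (\ref{eq:h}), $L$ contains $e^{i\phi_l}$, $h_s(\phi_l)$ and $h_s'(\phi_l)$. Since $h_0$ is algebraic, $L$ also contains $h_0(\phi_l)$ and $h_0'(\phi_l)$, and therefore $E_s(\phi_l)$ and $E_s'(\phi_l)$.

Apply Proposition~\ref{prop:as}, with $m=0$, to the $2k$ distinct pairs $(te^{\sigma i\phi_l},\sigma)$. It gives $\td K_1\geq6k+1$. But by (\ref{eq:jet}), for each $l$, two of the six entries of $y^+(te^{i\phi_l})$ and $y^-(te^{-i\phi_l})$ are determined over $L$ by the other four. So $\td K_1\leq2k+4k$, a contradiction.
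\qed

For example, take $h_0=1$, $a=0$, $b=\sqrt2$ and $t=1$. We obtain the support function
$$h(\varphi)=\operatorname{Re}\sum_{k\geq0}\frac{e^{ik\varphi}}{k!\,(i)_k\,(\sqrt2)_k}.$$
It defines an oval, since $|h+h''-1|\leq\sum_{k\geq2}(k^2-1)/|k!\,(i)_k(\sqrt2)_k|<1/2$. This table has finitely many orbits of each period. In particular it has no curve of periodic points, of any period or homotopy type.

\begin{theorem}\label{teo:count}
Let $h_0$ be algebraic and $(a,b)$ admissible, and let $I$ be the open set of $t$ for which $h_s$ is an oval. Given $n\geq2$ and $c\in\R$, the values $t\in I$ for which $T_{h_s}^n$ has a fixed point with trace $c$ have no accumulation point in $I$.

Consequently, for all but countably many $t\in I$, every periodic orbit is nonresonant, and for each period there are finitely many orbits, at least one of them hyperbolic.
\end{theorem}

\Proof
Suppose that these values accumulate at $t_*\in I$. The triples $(t,\varphi,\theta)$ with $t\neq t_*$, for which $(\varphi,\theta)$ is a fixed point with trace $c$, form a semianalytic set. It accumulates at a point of $\{t_*\}\times C_n$. So it contains an analytic arc along which $t(\tau)$ is nonconstant, and we center the arc at a point where $t\neq0$.

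Let $\phi_1,\dots,\phi_k$ be all the distinct germs among the $\varphi_j$, constant or not. The germs $te^{\pm i\phi_l}$ are nonconstant, because their modulus is $|t|$. So Proposition~\ref{prop:as}, with $m=0$, gives $\td K_1\geq6k+1$.

Let $L$ be the algebraic closure in $\K$ of the field generated by $t$, the $2k$ coordinates of the vertices and the $k$ curvatures. By (\ref{eq:nonconst}), the equation $\Theta=c$ is a nontrivial relation among the curvatures, with coefficients algebraic over the coordinates. Hence $\td L\leq3k$. As in the previous proof, $L$ contains $e^{i\phi_l}$, $E_s(\phi_l)$ and $E_s'(\phi_l)$, and now also $E_s''(\phi_l)$. By (\ref{eq:jet}), $y^+(te^{i\phi_l})$ is determined over $L$ by $y^-(te^{-i\phi_l})$. So $\td K_1\leq3k+3k$, a contradiction.

For the second statement, let $n$ run over the integers $\geq2$ and $c$ over the numbers $2\cos2\pi\rho$, $\rho\in\Q$. Nonresonant orbits are isolated, and so finite in number for each period. An inscribed convex $n$-gon of maximal perimeter gives an $n$-periodic orbit. When nondegenerate, it is hyperbolic by the criterion of MacKay and Meiss \cite{mm}.
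\qed

\begin{corollary}
Under the hypotheses of Theorem~\ref{teo:count}, for almost every $t\in I$ all elliptic periodic orbits are stable.
\end{corollary}

\Proof
The nondegenerate periodic orbits lie on countably many analytic branches parametrized by $t$. By Theorem~\ref{teo:count} the trace is a nonconstant analytic function on each branch. So for almost every $t$ all elliptic orbits have Diophantine rotation angle. By R\"ussmann's theorem \cite{rus}, such a fixed point of an analytic area-preserving map is stable.
\qed

\subsection{Perturbations of smooth ovals}

When $h_0$ is only smooth, its values at the vertices are arbitrary and there is no curve selection lemma. The second difficulty is met by the following consequence of Sard's theorem. A map is \emph{flat} at a point if its Taylor series there vanishes.

\begin{lemma}\label{lem:formal}
Let $\Phi$ be a $C^\infty$ map from an open set $O\subset\R^k\times\R^3$ to a Euclidean space. Almost every $s_0\in\R^3$ has the following property. For each zero $(x_0,s_0)$ of $\Phi$ there is a smooth germ $x(s)$, with $x(s_0)=x_0$, such that $\Phi(x(s),s)$ is flat at $s_0$.
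\end{lemma}

\Proof
Let $S\subset O$ be a submanifold, covered by countably many charts. Consider a zero of $\Phi$ in $S$ at which $\Phi|_S$ is not flat. In a chart, some partial derivative, possibly of order zero, of some component of $\Phi|_S$ vanishes at this point and has nonzero differential there. So all such zeros lie in countably many hypersurfaces of $S$.

Start with $S=O$ and repeat the argument on each hypersurface obtained. This gives a countable family of submanifolds such that each zero of $\Phi$ lies on one of them, $S$, with $\Phi|_S$ flat at that zero. By Sard's theorem, almost every $s_0$ is a regular value of all the projections $S\to\R^3$. A local section through $(x_0,s_0)$ is the required germ.
\qed

The first difficulty is met by counting Taylor coefficients in $(a,b)$. Up to order $m$, a resonance imposes about $m^2/2$ conditions, while $h_0$ supplies only about $m$ new quantities at each vertex.

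\begin{theorem}\label{teo:smooth}
Let $h_0$ be any $C^\infty$ function on $S^1$. For Lebesgue almost every $s=(t,a,b)$ such that $h_s$ is an oval, every periodic orbit of $T_{h_s}$ is nonresonant. For each period there are then finitely many orbits, at least one of them hyperbolic.
\end{theorem}

\Proof
The last sentence follows from the first as in Theorem~\ref{teo:count}. We may discard the null set where $t=0$ or $(a,b)$ is not admissible.

Consider a resonant orbit of period $n$, with trace $c=2\cos2\pi\rho$, $\rho\in\Q$. Let $\phi=(\phi_1,\dots,\phi_k)$ be the normal directions at its distinct vertices, and let $w$ be the word of length $n$ giving the order in which they are visited. From now on $P_l$ and $\kappa_l$ denote the point and the curvature of the oval $h_s$ at $\phi_l$. They are smooth functions of $(\phi,s)$.

By (\ref{eq:nonconst}), some partial derivative $Q$ of $\Theta-c$ with respect to the curvatures, possibly of order zero, satisfies $Q=0$ and $\partial Q/\partial\kappa_{l_0}\neq0$ at this orbit, for some $l_0$. There are countably many choices of $(n,c,k,w,Q,l_0)$, and we fix one. Let $O$ be the open set of $(\phi,s)$ where $h_s$ is an oval, the $\phi_l$ are distinct and $\partial Q/\partial\kappa_{l_0}\neq0$. On $O$ consider the smooth system formed by $Q=0$ and by the second equation of (\ref{eq:refl}) at each of the $n$ impacts. By Lemma~\ref{lem:formal}, it is enough to prove that this system has no formal solution $\phi(s)$ based at a point of $O$ with parameter $s_0=(t_0,a,b)$, where $t_0\neq0$ and $(a,b)$ is admissible.

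Suppose that it has one. Write $s=(t_0+\tau,a+\epsilon_1,b+\epsilon_2)$ and $t=t_0+\tau$. Take
$$m=2k,\qquad d=d_m=2k^2+3k+1,$$
and reduce all Taylor series modulo $\mm^{m+1}$. Then $\phi_l$, $\kappa_l$ and the coordinates of $P_l$ belong to $\Lambda_m\otimes\K$, and each has $d$ coefficients in $\K$. Let $\bar\phi_l\in\R[[\tau]]$ be the reduction of $\phi_l$ modulo $\mm$, and put $z_l^\pm=te^{\pm i\bar\phi_l}$. At $\tau=0$ the derivative of $z_l^\pm$ is $e^{\pm i\bar\phi_l}(1\pm it_0\bar\phi_l')\neq0$, so these series are nonconstant. The $2k$ pairs $(z_l^\sigma,\sigma)$ are distinct, and Proposition~\ref{prop:as} gives
\begin{equation}\label{eq:big}
\td K_1\geq6kd+1.
\end{equation}

Let $L$ be the algebraic closure in $\K$ of the field generated by
\begin{itemize}
\item $t$ and the coefficients of the coordinates of $P_1,\dots,P_k$;
\item the coefficients of the $\kappa_l$ with $l\neq l_0$;
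\item the series $h_0^{(p)}(\bar\phi_l)$, for $0\leq p\leq m+2$ and $1\leq l\leq k$.
\end{itemize}
Then
\begin{equation}\label{eq:small}
\td L\leq1+(3k-1)d+k(m+3).
\end{equation}

Suppose that $x\in\Lambda_m\otimes\K$ is a root of a polynomial over $\Lambda_m\otimes L$, and that it is a simple root modulo $\mm$. Solving order by order shows that $x\in\Lambda_m\otimes L$. Applied to the square roots in the chord lengths and in (\ref{eq:refl}), this shows that $e^{i\phi_l}$ and the coefficients of the polynomial $Q$ lie in $\Lambda_m\otimes L$. Applied to the equation $Q=0$, it shows the same for $\kappa_{l_0}$. By (\ref{eq:h}), $h_s$, $h_s'$ and $h_s''$ at $\phi_l$ lie in $\Lambda_m\otimes L$.

The difference $\delta_l=\phi_l-\bar\phi_l$ is nilpotent. It equals $-i\log(e^{i\phi_l}/e^{i\bar\phi_l})$, where the logarithmic series is finite, so $\delta_l\in\Lambda_m\otimes L$. Therefore, for $p\leq2$,
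$$h_0^{(p)}(\phi_l)=\sum_{q=0}^m h_0^{(p+q)}(\bar\phi_l)\,\frac{\delta_l^q}{q!}\in\Lambda_m\otimes L.$$
Subtracting, we find that $E_s$, $E_s'$ and $E_s''$ at $\phi_l$ lie in $\Lambda_m\otimes L$.

Finally, the differential equation expresses each $D^qy^\pm$ as the product of $y^\pm$ by a matrix polynomial in $z$. Hence
$$y^\pm(te^{\pm i\phi_l})=\sum_{q=0}^m\frac{(\pm i\delta_l)^q}{q!}\,(D^qy^\pm)(z_l^\pm)=U_l^\pm\,y^\pm(z_l^\pm),$$
where $U_l^\pm$ has entries in $\Lambda_m\otimes L$ and is the identity modulo $\mm$. In particular $U_l^+$ is invertible. By (\ref{eq:jet}), the coefficients of $y^+(z_l^+)$ belong to the field generated over $L$ by the $3d$ coefficients of $y^-(z_l^-)$. Since $z_l^\pm\in L$, we get from (\ref{eq:small})
$$\td K_1\leq\td L+3kd\leq6kd+1-d+k(m+3).$$
But $k(m+3)=2k^2+3k=d-1$, so $\td K_1\leq6kd$. This contradicts (\ref{eq:big}).
\qed

\section{Final remarks}

The function $E_s$ tends to zero with $t$ in every $C^r$ or analytic norm. Since the nondegeneracy of all orbits of a given period is an open condition \cite{dop}, Theorems \ref{teo:count} and \ref{teo:smooth} recover the generic finiteness and nondegeneracy of \cite{dop}, in each of these topologies. Theorem~\ref{teo:finite} cannot include $t=0$, as the circle shows. Nor can it include every analytic $h_0$, since one may take $h_0=1-E_s$.

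We have not obtained the corresponding statement for invariant curves. The natural conjecture is that, for almost every parameter, all homoclinic and heteroclinic points of $T_{h_s}$ are also transversal. A tangency is a condition on infinitely many vertices, and the count made here does not apply to it.

Two other questions remain. Theorem~\ref{teo:count} does not identify its exceptional parameters, so we do not know whether the example after Theorem~\ref{teo:finite} has a degenerate orbit. And our method needs a transcendental boundary. It would be interesting to know whether almost every algebraic oval of a fixed degree at least three has only nondegenerate periodic orbits.

\end{document}
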